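\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title{Near resonances and Lyapunov stability of elliptic equilibria
in two and three degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit polynomial Hamiltonian with two degrees of freedom
whose origin is a non-resonant, Lyapunov unstable elliptic equilibrium,
and we determine exactly which frequencies make it unstable. In three
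or more degrees of freedom we give unstable polynomial examples for
every indefinite frequency vector, including the Diophantine ones.
Conversely, we prove that a real analytic elliptic equilibrium with two
degrees of freedom is always stable when the ratio of its frequencies
is a Bruno number. Both directions rely on normal forms near a
resonance, with the detuning kept as a small parameter.
\end{abstract}

\section{Introduction and motivation}

This article concerns the motion near an elliptic equilibrium of a real
analytic Hamiltonian
\begin{equation}\label{equ:H}
H(z)=\sum_{j=1}^d\omega_jI_j+O(|z|^3),\qquad
I_j=\tfrac12(x_j^2+y_j^2),
\end{equation}
where $z=(z_1,\dots,z_d)$, $z_j=(x_j,y_j)\in\RM^2$ and $\omega_j\neq0$.
The origin is \emph{stable} if orbits that start close enough to it
remain in any prescribed neighbourhood. When the $\omega_j$ all have
the same sign, this follows from the conservation of energy. We
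therefore assume that $\omega$ is \emph{indefinite}. After renumbering
and rescaling time,
\[
\omega_1=\alpha>0,\qquad \omega_2=-1 .
\]
For which $\omega$ can such an equilibrium be unstable?

Unstable examples with resonant (rationally dependent) frequencies are
classical~\cite{cherry}. For non-resonant $\omega$ the Birkhoff normal
form is integrable to all orders, so it cannot reveal an instability.
When $d=2$, the theorem of Arnold and Moser~\cite{arnold,SM} gives
stability unless this normal form vanishes identically on the line
$\omega\cdot I=0$. Smooth unstable examples were constructed by
Douady~\cite{douady} for $d\geq3$, and Gevrey ones by
Trujillo~\cite{trujillo} for $d=2$ and any $\alpha$.

The first analytic non-resonant examples are due to Fayad~\cite{fayad}.
They are entire functions given by lacunary series. They cover all
non-resonant indefinite $\omega$ when $d\geq4$, and some Liouville
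vectors when $d=3$. More recently, Fayad, Paradela, Saprykina and
Seara~\cite{FPSS} proved, in higher dimension, that instability is
dense among locally integrable analytic Hamiltonians. Two cases were
left open in~\cite{fayad}: non-resonant equilibria with $d=2$, and
Diophantine equilibria with $d=3$. We settle both, by means of
polynomials. We know of no earlier non-resonant polynomial example in
any dimension.

For fixed points of analytic area-preserving maps, stability holds
under the Bruno condition (R\"ussmann~\cite{russmann}; see~\cite{FK}
for Herman's theorem on smooth maps), and it can fail for Liouville
rotation numbers (Berger~\cite{berger}). These results do not decide
the case of an equilibrium with $d=2$, where one has to control a whole
family of energy levels whose rotation number varies with the energy.

Our starting point is the treatment of \emph{near resonances} by
Bourebai, Ghomari and V\~u Ng\d{o}c~\cite{BGV}. To compute the spectrum
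of a nearly resonant Schr\"odinger operator, they normalize with
respect to the neighbouring resonant oscillator and count the detuning
$\varepsilon$ as part of the perturbation. The detuning and the
resonant coupling then appear side by side in the normal form, and can
be compared. We apply this comparison to
\begin{equation}\label{equ:Halpha}
H_\alpha=(\alpha I_1-I_2)\,P(z_1)P(z_2),\qquad P(x,y)=(1+xy)^2+x^4 .
\end{equation}
The mechanism of escape is that of~\cite{fayad}: a drift along a
resonance, driven by a coupling so weak that its second order effects
are negligible. In~\cite{fayad} the coupling constant is the action of
an additional oscillator. Here it is the energy itself, which saves one
degree of freedom. The quartic $P$ supplies all the resonant terms at
once, and creates no twist at first order.

Let $p_n/q_n$ be the convergents of an irrational $\alpha$. We call
$\alpha$ a \emph{Bruno number} if $\sum q_n^{-1}\log q_{n+1}<\infty$,
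and a \emph{Cremer number} if $\sup q_n^{-1}\log q_{n+1}=\infty$. Bruno
numbers have full measure, and Cremer numbers form a dense $G_\delta$
set. The results come in the following order.

Section~\ref{sec:prep} computes the resonant averages associated with
$P$ (Proposition~\ref{prop:FG}).

Section~\ref{sec:unstable} proves that $H_\alpha$ is unstable for every
Cremer number $\alpha$ (Theorem~\ref{theo:two}). It also proves that,
for $d\geq3$, every indefinite $\omega$ is the frequency vector of an
unstable polynomial of degree $12$ (Theorem~\ref{theo:three}).

Section~\ref{sec:stable} shows that the restriction on $\alpha$ cannot
be dropped when $d=2$: if $\alpha$ is a Bruno number, every analytic
Hamiltonian~\eqref{equ:H} is stable, with no non-degeneracy assumption
(Theorem~\ref{theo:bruno}).

Section~\ref{sec:threshold} returns to $H_\alpha$ and shows that, for
irrational $\alpha$, the Cremer condition is also necessary for its
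instability (Theorem~\ref{theo:sharp}).

\section{Preparation: resonant averages of a Poisson kernel}
\label{sec:prep}

We put $u_j=(x_j-iy_j)/\sqrt2=\sqrt{I_j}\,e^{i\theta_j}$ and
$v_j=(x_j+iy_j)/\sqrt2$. Along the flow of $H$ we have
$\dot f=\{f,H\}$, where
\[
\{f,g\}=\sum_j(\partial_{\theta_j}f\,\partial_{I_j}g-
\partial_{I_j}f\,\partial_{\theta_j}g)
=i\sum_j(\partial_{u_j}f\,\partial_{v_j}g-
\partial_{v_j}f\,\partial_{u_j}g).
\]
We shall often use the classical change of time: if $h>0$, the
Hamiltonians $K$ and $hK$ have the same oriented orbits on $\{K=0\}$.

Since $xy+ix^2=iI+iu^2$, we can write
\[
P=|1+iI+iu^2|^2=(1+I^2)\,|1-w|^2,\qquad
w:=\frac{-iu^2}{1+iI},\qquad |w|^2=\frac{I^2}{1+I^2}.
\]
Hence $P>0$, and its inverse is a Poisson kernel:
\begin{equation}\label{equ:poisson}
\frac1P=\frac{1-|w|^2}{|1-w|^2}=1+\sum_{m\geq1}(w^m+\bar w^m).
\end{equation}
Set $U=1/(P(z_1)P(z_2))$ and $w_j=w(z_j)$.

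Let $p,q\geq1$ be coprime, and consider the resonant oscillator
$N_*=\frac pqI_1-I_2$. Its flow $\varphi_t$ consists of isometries and
has period $2\pi q$. The harmonic $e^{2i(m\theta_1+n\theta_2)}$ is
invariant exactly when $(m,n)\in\ZM(q,p)$. By~\eqref{equ:poisson}, the
average of $U$ along $\varphi_t$ is therefore
\[
U_*=\operatorname{Re}\frac{1+W}{1-W},\qquad W:=w_1^qw_2^p .
\]
We introduce
\begin{equation}\label{equ:FG}
F=-\operatorname{Im}\frac{1+W}{1-W}
=\frac{-2\operatorname{Im}W}{|1-W|^2},\qquad
G=\frac1{2\pi q}\int_0^{2\pi q}t\,\{F,U-U_*\}\circ\varphi_t\,dt .
\end{equation}

\begin{prop}\label{prop:FG}
We have $\{F,N_*\}=0$ and $\{G,N_*\}=\{F,U-U_*\}$. For each closed ball
$B\subset\RM^4$ centred at $0$ there are $c_1,C_1>0$, independent of
$p$ and $q$, such that on $B$
\[
\{U_*,F\}\geq c_1F^2,\qquad \norm{F}_{C^1}+\norm{G}_{C^1}\leq C_1 .
\]
\end{prop}

\begin{proof}
The function $W$ is invariant under $\varphi_t$, hence so is $F$. It
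follows that $\{F,U-U_*\}$ has zero average, and the identity for $G$
is an integration by parts.

The argument of $w$ is $2\theta$ plus a function of $I$, and
$\partial_I\log|w|=1/(I(1+I^2))$. Where $W\neq0$ this gives
\[
\{\operatorname{Im}W,\operatorname{Re}W\}
=2|W|^2\Big(\frac{q^2}{I_1(1+I_1^2)}+\frac{p^2}{I_2(1+I_2^2)}\Big).
\]
The map $W\mapsto(1+W)/(1-W)$ is holomorphic, with Jacobian
$4|1-W|^{-4}\geq\frac14$. Thus $\{U_*,F\}\geq c|W|^2$ on $B$, with
$c>0$ depending only on $B$. On $B$ we also have
$|w_j|\leq\vartheta$ for some $\vartheta<1$, so that
$|F|\leq2(1-\vartheta)^{-2}|W|$. This proves the first inequality.

Finally $\norm{F}_{C^2}\leq C(p+q)^2\vartheta^{p+q-2}$, and the
derivatives of $U_*$ are bounded in terms of those of $U$. Hence
$\norm{G}_{C^1}\leq Cq(p+q)^2\vartheta^{p+q-2}$. Both quantities are
bounded independently of $p$ and $q$.
\end{proof}

\section{Instability in near resonance}
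\label{sec:unstable}

\subsection{Detuning against coupling}

Consider the nearly resonant Hamiltonian
\[
K_{\varepsilon,E}=N_*+\varepsilon I_1-EU .
\]
As in~\cite{BGV}, we regard $\varepsilon I_1-EU$ as a single
perturbation of $N_*$. The first order normal form is
$N_*+\varepsilon I_1-EU_*$, and $F$ is monotone along its flow as long
as the last term dominates the detuning. The next lemma transfers this
to the full system.

\begin{lemm}\label{lemm:escape}
For each ball $B$ there is $c>0$, independent of $p$ and $q$, with the
following property. Let $z\in B$ be a point where $EF(z)>0$, and put
$f=|F(z)|$. If
\[
|E|\leq cf^2\qquad\text{and}\qquad|\varepsilon|\leq c|E|f^2,
\]
then the forward orbit of $z$ under $K_{\varepsilon,E}$ leaves $B$.
\end{lemm}

\begin{proof}
We treat $E>0$; the other case is symmetric. Put $\tilde F=F+EG$. By
Proposition~\ref{prop:FG},
\[
\{\tilde F,K_{\varepsilon,E}\}
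=E\{U_*,F\}+\varepsilon\{\tilde F,I_1\}-E^2\{G,U\}.
\]
Since $f\leq C_1$, for small $c$ we have $E\leq1$ and $|EG|\leq f/4$ on
$B$. In particular $\tilde F(z)\geq3f/4$. At any point of $B$ where
$\tilde F\geq3f/4$ we have $F\geq f/2$, and so
\[
\{\tilde F,K_{\varepsilon,E}\}\geq\tfrac14c_1Ef^2-C(|\varepsilon|+E^2)
\geq\tfrac18c_1Ef^2
\]
if $c$ is small enough. Hence $\tilde F$ grows at least linearly while
the orbit stays in $B$. As $\tilde F$ is bounded on $B$, the orbit
leaves.
\end{proof}

\subsection{Polynomial examples}

We call the origin \emph{strongly unstable} if, for every neighbourhood
$V$ of $0$ and every ball $B$, some forward orbit starting in $V$
leaves $B$.

\begin{theo}\label{theo:two}
If $\alpha>0$ is a Cremer number or a rational number, the origin is
strongly unstable for the polynomial $H_\alpha$ of~\eqref{equ:Halpha},
which has degree $10$ and quadratic part $\alpha I_1-I_2$.
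\end{theo}

\begin{proof}
For any $p/q$ we have
\[
U\cdot(H_\alpha-E)=K_{\varepsilon,E},\qquad\varepsilon=\alpha-p/q .
\]
So the orbits of $H_\alpha$ of energy $E$ are orbits of
$K_{\varepsilon,E}$.

Fix $B$ and a small $r>0$, and let
$\mathcal T=\{I_1=r,\ I_2=\alpha r\}$. On this torus $H_\alpha=0$ and
$\partial_{I_1}H_\alpha>0$. Moreover $|W|$ is constant on $\mathcal T$,
equal to a number $\mu$ with
\[
e^{-A(p+q)}\leq\mu\leq e^{-A'(p+q)},
\]
where $A,A'>0$ depend only on $r$ and $\alpha$. Choose
$z_*\in\mathcal T$ with $W(z_*)=-i\mu$, so that $F(z_*)\geq\mu$. For
small $E>0$ there is a point $z$ with $H_\alpha(z)=E$ and
$|z-z_*|\leq C_rE$, uniformly with respect to $z_*\in\mathcal T$. Then
$F(z)\geq\mu-C_1C_rE$.

If $\alpha$ is rational, take $p/q=\alpha$. Then $\varepsilon=0$, and
Lemma~\ref{lemm:escape} applies for all small $E$.

If $\alpha$ is a Cremer number, take $p/q=p_n/q_n$ along a subsequence
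on which $q_n^{-1}\log q_{n+1}\to\infty$, and put $E=\mu^3$. Then
$\mu\to0$, and eventually $F(z)\geq\mu/2$ and
$|\varepsilon|\leq1/q_{n+1}\leq\mu^6$. So Lemma~\ref{lemm:escape}
applies for large $n$.

In both cases, orbits starting arbitrarily close to $\mathcal T$ leave
$B$. Since $r$ is arbitrarily small, the theorem follows.
\end{proof}

With a third oscillator we can cancel the detuning, as in~\cite{fayad},
and the arithmetic condition disappears.

\begin{theo}\label{theo:three}
Let $d\geq3$ and $\omega=(\alpha,-1,\omega_3,\dots,\omega_d)$, with any
$\alpha>0$. The origin is strongly unstable for the polynomial of
degree $12$
\[
H=(\omega\cdot I+I_1I_3)\,P(z_1)P(z_2).
\]
Thus, for $d\geq3$, a frequency vector is that of an unstable
polynomial Hamiltonian if and only if it is indefinite.
\end{theo}

\begin{proof}
The actions $I_3,\dots,I_d$ are conserved. Fix a small $r>0$. Choose
$p/q$ such that $a=p/q-\alpha$ satisfies $0<a<r$ and
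$|\omega_3|a<\alpha r$. Where $I_3=a$ and $I_j=0$ for $j\geq4$, we have
\[
U\cdot(H-E)=K_{0,E}+\omega_3a .
\]
At energy $E$, the variables $(z_1,z_2)$ therefore follow orbits of
$K_{0,E}$. On the torus $I_1=r$, $I_2=pr/q+\omega_3a>0$ we have $H=0$
and $\partial_{I_1}H>0$, and there is a point where $F>0$. Increasing
$I_1$ slightly gives points with arbitrarily small $E>0$ and with $F$
bounded below. Lemma~\ref{lemm:escape} applies to them, and all their
actions are $O(r)$.
\end{proof}

\begin{rema}
Kolmogorov non-degeneracy does not prevent this instability. For a
Cremer number $\alpha$, consider the rational function
$(\alpha I_1-I_2)/(U+I_1)$, which is analytic on $\RM^4$. Its Birkhoff
normal form is $(\alpha I_1-I_2)(1-I_1)+O(|I|^3)$, with Hessian
determinant $-1$ at the origin. At energy $E=\alpha-p_n/q_n$ its orbits
are orbits of $K_{0,E}$. The proof of Theorem~\ref{theo:two} applies,
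with $|E|\leq\mu^6$ and $W(z_*)=\mp i\mu$ according to the sign of $E$.
This is an analytic counterpart of the examples of~\cite{trujillo},
where the resonance is also selected by the energy.
\end{rema}

\section{Stability for Bruno frequencies in two degrees of freedom}
\label{sec:stable}

\begin{theo}\label{theo:bruno}
Let $H=\alpha I_1-I_2+O(|z|^3)$ be real analytic near $0\in\RM^4$. If
$\alpha$ is a Bruno number, the origin is stable.
\end{theo}

\begin{rema}
By~\cite{trujillo} this is false in Gevrey classes, even for
Diophantine $\alpha$. The delicate case is that of energy levels with
no twist at any order, whose rotation number varies and crosses the
rationals. Lemma~\ref{lemm:residue} shows that, for analytic $H$, such
levels carry no resonant term.
\end{rema}

Exchanging $z_1$ and $z_2$ and replacing $H$ by $-H/\alpha$ changes
$\alpha$ into $1/\alpha$, which is again a Bruno number. It is
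therefore enough to confine the orbits with $H\leq0$.

\subsection{A twist criterion}

We use Moser's small twist theorem
(\cite{moser}, \cite[\S\S32--34]{SM}) in the following form. Let $\ell$
be real analytic with $\ell'\neq0$ on $[1,2]$. Consider a real analytic
map
\begin{equation}\label{equ:twistmap}
(\theta,J)\mapsto\big(\theta+\theta_0+\gamma\ell(J)+\gamma g_1(\theta,J),\
J+\gamma g_2(\theta,J)\big),\qquad0<|\gamma|\leq1,
\end{equation}
such that every essential closed curve meets its image. If $g_1$ and
$g_2$ are small enough on a fixed complex neighbourhood of
$(\RM/2\pi\ZM)\times[1,2]$, the map has an invariant graph in this
annulus. The required smallness does not depend on $\gamma$ or
$\theta_0$.

\begin{lemm}\label{lemm:twist}
Consider a family, real analytic in $(z,s)$,
\[
K_s=\rho(s)I_1-I_2+\sigma(s)+s^j\big(\beta I_1^n+O(|z|^{2n+1})+O(s)\big),
\]
where $\rho(0)>0$, $\sigma(0)=0$, $j\geq0$, $n\geq2$ and $\beta\neq0$.
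For each $\eta>0$ there is $\eta'>0$ such that, for $|s|<\eta'$, every
orbit in $\{K_s=0\}$ that starts in $\{|z|<\eta'\}$ stays in
$\{|z|<\eta\}$.
\end{lemm}

\begin{proof}
Near the origin we have $I_2\leq C(I_1+|s|)$ on $\{K_s=0\}$, so it
suffices to bound $I_1$. Put $I=\delta J$ and $\gamma=s^j\delta^{n-1}$,
with $\delta$ small and $|s|\leq\delta^{n+1}$. For
$\frac12\leq J_1\leq3$ the level set is a graph
\[
J_2=\rho J_1+\sigma/\delta+
\gamma\big(\beta J_1^n+g(J_1,\theta_1,\theta_2)\big),
\]
with $g=O(\delta^{1/2})$ on a fixed complex neighbourhood. If
$\gamma=0$, then $I_1$ is conserved. Otherwise the return map to
$\{\theta_2=0\}$ has the form~\eqref{equ:twistmap}, with
$\ell=2\pi n\beta J^{n-1}$ and $g_1,g_2=O(\delta^{1/2})$. It is exact
symplectic, so it has the intersection property. Its invariant graph
generates an invariant torus, which separates $\{I_1\leq\delta/2\}$
from $\{I_1\geq3\delta\}$ in the level set. As $\delta$ is arbitrarily
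small, the lemma follows.
\end{proof}

\subsection{Normal form along the Lyapunov family}

In the rest of Section~\ref{sec:stable}, \emph{degree} means degree in
$z_1$ alone, and $\OO_m$ denotes the functions that are $O(|z_1|^m)$.
Note that $\{\OO_m,\OO_{m'}\}\subset\OO_{m+m'-2}$.

\begin{prop}\label{prop:lyap}
In suitable real analytic symplectic coordinates,
$H=b(I_2)+c(I_2)I_1+\OO_3$, with $b'(0)=-1$ and $c(0)=\alpha$.
\end{prop}

\begin{proof}
Since $\alpha\notin\ZM$, Lyapunov's centre theorem~\cite[\S\S16--17]{SM}
provides an analytic invariant surface tangent to the $z_2$-plane. It
is symplectic, so we may choose Darboux coordinates in which it is
$\{z_1=0\}$. The normal form converges in one degree of freedom, so we
may also assume that $H=b(I_2)$ on this surface. By invariance, $H$ has
no term of degree one.

The term of degree two is determined by the normal variational
equation, which we reduce by Floquet theory. Rescale time so that $z_2$
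follows the $2\pi$-periodic flow $\psi_t$ of $-I_2$. Let
$X(t,z_2)\in SL_2(\RM)$ be the fundamental solution. Then
$X(t,0)=e^{t\alpha\mathsf J}$, where $\mathsf J$ is the standard
symplectic matrix. Since $2\alpha\notin\ZM$, we can write
$X(2\pi,z_2)=e^{2\pi L(z_2)}$ with $L$ analytic and
$L(0)=\alpha\mathsf J$. By local uniqueness of the logarithm,
$L\circ\psi_t=XLX^{-1}$. Thus $Y=Xe^{-tL}$ is a $2\pi$-periodic
cocycle, with $Y(t,0)=\mathrm{Id}$.

The mean $M(z_2)$ of $Y$ over a period satisfies
$M(\psi_tz_2)Y(t,z_2)=M(z_2)$. Its determinant is invariant under
$\psi_t$, and we normalize it to $1$. In the variable $Mz_1$, the
matrix of the equation is $MLM^{-1}$. This matrix is invariant, hence a
function of $I_2$, and a further conjugation depending on $I_2$ makes
it a multiple of $\mathsf J$. The resulting change of frame is the
identity at $z_2=0$, so it has an analytic logarithm. It is therefore
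induced by the time-one map of a Hamiltonian that is quadratic in
$z_1$. This map gives the required coordinates.
\end{proof}

We label the energy levels by $H=b(s)$, so that $H\leq0$ corresponds to
$s\geq0$. By the implicit function theorem, $H-b(s)$ is the product of
a positive analytic function and
\begin{equation}\label{equ:Ks}
K_s=N_s+R,\qquad N_s=\rho(s)I_1-I_2+s,\qquad R\in\OO_3,
\end{equation}
where $\rho=-c/b'$, so that $\rho(0)=\alpha$.

We now let $u_j$, $v_j$ and $s$ be complex. A function is called
\emph{real} if it is real for real $z$ and $s$. Fix a small $r>0$, and
let $|s|\leq r^2/4$. Unless we speak of germs at the origin, functions
are holomorphic near the bidisc $\{z_1=0,\ |u_2|,|v_2|\leq r\}$.

\begin{defi}
Two Hamiltonians $K$ and $K'$ of the form~\eqref{equ:Ks} are
\emph{equivalent} if $K\circ\Phi=hK'$, where $h\in1+\OO_3$ and
$\Phi(z)=z+(\OO_2,\OO_3)$ is symplectic.
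\end{defi}

Let $\norm{f}_{\kappa,r'}$ be the sum of the moduli of the terms of the
Taylor series of $f$ at $|u_1|=|v_1|=\kappa$, $|u_2|=|v_2|=r'$. When
$s$ ranges over a set, each coefficient is measured by its supremum. We
always take $\kappa\leq r\leq r'$ and $\sup|\rho|\,\kappa^2\leq r^2/4$,
so that $\norm{\rho I_1+s}\leq\frac12\norm{I_2}$. Replacing each factor
$I_2=u_2v_2$ by $\rho I_1+s$ then gives a division
\begin{equation}\label{equ:division}
R=N_sQ+R^\flat,\qquad\|R^\flat\|\leq\norm{R},\qquad
\norm{Q}\leq2r^{-2}\norm{R}.
\end{equation}
If $R\in\OO_m$, then $Q,R^\flat\in\OO_m$. The remainder is a series
\[
R^\flat=\sum c_{abl}(s)M_{abl},\qquad
M_{abl}=u_1^av_1^b\times
\begin{cases}u_2^l&\text{if }l\geq0,\\ v_2^{-l}&\text{if }l<0,\end{cases}
\]
and
\begin{equation}\label{equ:divisor}
\{M_{abl},N_s\}=i\big((a-b)\rho(s)-l\big)M_{abl}.
\end{equation}
We write $[R]=\sum_ac_{aa0}I_1^a$.

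The elementary normalization step is the following. Let $R\in\OO_m$,
let $T$ be a sum of some of the terms of $R^\flat$, and suppose that
$\chi\in\OO_m$ solves $\{\chi,N_s\}=T$. Let $\Phi^t$ be the flow of
$\chi$. Dividing $N_s+R$ by $1+Q$ and composing with $\Phi^1$, we
obtain the equivalent Hamiltonian $N_s+R_+$, where
\begin{equation}\label{equ:step}
R_+=\frac{R^\flat}{1+Q}\circ\Phi^1-\int_0^1T\circ\Phi^t\,dt
\ \equiv\ R^\flat-T\pmod{\OO_{2m-2}}.
\end{equation}

\subsection{Holonomy and near resonances}

Near the loop $\{z_1=0,\ |u_2|=r,\ v_2=s/u_2\}$, the complex
hypersurface $\{K_s=0\}$ has coordinates $(u_1,v_1,u_2)$. Its complex
orbits are transverse to the sections $\{u_2=\text{const}\}$, and
$\{z_1=0\}$ is one of them. Following the orbits around the loop
defines the \emph{holonomy} $f_s$, a germ of diffeomorphism of
$(\CM^2,0)$. It is holomorphic in $s$, \emph{including at $s=0$}. Its
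linear part is $\operatorname{diag}(\lambda,\lambda^{-1})$, with
$\lambda=e^{2\pi i\rho(s)}$. An equivalence, or a change of the radius
of the loop, replaces $f_s$ by a conjugate germ.

If $\rho(s)\notin\QM$, the Poincar\'e--Dulac procedure formally
conjugates $f_s$ to
\begin{equation}\label{equ:PD}
(u,v)\mapsto\Big(\lambda u\big(1+\textstyle\sum_{n\geq1}b_n(uv)^n\big),\
\lambda^{-1}v\big(1+\sum_{n\geq1}b_n'(uv)^n\big)\Big).
\end{equation}
The germ $f_s$ is formally linearizable if and only if all the $b_n$
and $b_n'$ vanish. Each of them is a polynomial in $\lambda^{\pm1}$,
the Taylor coefficients of $f_s$, and the numbers $(\lambda^k-1)^{-1}$.
So they are all meromorphic on the same disc $|s|<r^2/4$, and
holomorphic at $0$.

\begin{lemm}\label{lemm:mean}
Fix $s$ with $\rho(s)\notin\QM$, and let $R\in\OO_m$. If the holonomy
of $N_s+R$ is formally linearizable, then $[R]\in\OO_{2m-2}$.
\end{lemm}

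\begin{proof}
In any bounded range of degrees, the non-zero divisors
in~\eqref{equ:divisor} are bounded below. We may thus
apply~\eqref{equ:step}, with $T$ the part of $R^\flat-[R]$ of degree
less than $2m-2$. If the conclusion fails, we obtain
$N_s+\beta I_1^n+\OO_{2n+1}$ with $\beta\neq0$. The holonomy of this
Hamiltonian has the form~\eqref{equ:PD} up to terms of order $2n$, with
$b_{n-1}=2\pi in\beta\neq0$. This is a contradiction.
\end{proof}

We next choose a domain $S_+$ for the parameter. If $\rho$ is constant,
$S_+$ is a small disc centred at $0$. Otherwise
$\rho=\alpha\pm\zeta^\nu$ for some $\nu\geq1$, where $\zeta(s)$ is a
real analytic coordinate with $\zeta(0)=0$ and $\zeta'(0)>0$. We then
take the sector
\[
S_+=\{0<|\zeta|^\nu<\varrho,\ |\arg\zeta|<\pi/(2\nu)\},
\]
with $\varrho$ small and such that $\alpha+\varrho$ and
$\alpha-\varrho$ are both Diophantine. The function $\rho$ maps $S_+$
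biholomorphically onto a half-disc centred at $\alpha$, whose diameter
is vertical. In particular, for $(k,l)\in\ZM^2\setminus\{0\}$, the
zeros of $k\rho-l$ in $S_+$ are simple, real and positive.

From now on $S$ is either $\{0\}$ or $S_+$. We consider the condition
\begin{center}
(L)\quad $f_s$ is formally linearizable for all $s\in S$ such that
$\rho(s)\notin\QM$.
\end{center}
It is invariant under equivalence. It makes no direct demand on the
resonant levels, but these can be reached by letting the detuning tend
to zero.

\begin{lemm}\label{lemm:residue}
Let $R\in\OO_m$ be real and holomorphic in $s\in S$, and suppose that
$N_s+R$ satisfies \textup{(L)}. If $s_0\in S$, $a+b<2m-2$ and
$(a-b)\rho(s_0)=l$, then $c_{abl}(s_0)=0$.
\end{lemm}

\begin{rema}
The proof examines the squares of the resonant coefficients that appear
at second order in the normal form. Such terms were used
in~\cite{gong,fayad} to produce divergent Birkhoff normal forms; see
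also~\cite{krikorian}.
\end{rema}

\begin{proof}[Proof of Lemma~\ref{lemm:residue}]
For $a=b$ and $l=0$, this follows from Lemma~\ref{lemm:mean} by
continuity. In the remaining case $\rho(s_0)$ is rational, so $s_0>0$.
The detuning $\varepsilon=\rho(s)-\rho(s_0)$ is then a local coordinate
at $s_0$.

Suppose that the assertion fails at $s_0$, and let $k<2m-2$ be the
least degree in which it fails. In lower degrees the resonant
coefficients are divisible by $\varepsilon$. Hence~\eqref{equ:step}
removes all the terms of degree less than $k$, holomorphically for $s$
near $s_0$. We obtain $N_s+R'$ with $R'=T_k+\OO_{k+1}$, where $T_k$ is
the part of degree $k$ of $R^\flat$. We know that $[T_k]=0$.

For $s$ near $s_0$ with $\rho(s)\notin\QM$, solve $\{\chi,N_s\}=T_k$
by~\eqref{equ:divisor}. The time-one map of $\chi$ transforms $N_s+R'$
into $N_s+R''$, where
\[
R''=R'-T_k+\tfrac12\{T_k,\chi\}+\OO_{2k-1}\ \in\ \OO_{k+1}.
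\]
By Lemma~\ref{lemm:mean}, $[R'']\in\OO_{2k}$. So the coefficient of
$I_1^{k-1}$ in $[R'']$ is zero. For $a+b=k$ we have
$\{u_1^bv_1^a,u_1^av_1^b\}=-ik(a-b)I_1^{k-1}$, while brackets in the
variable $z_2$ contribute only to $\OO_{2k}$. Therefore
\[
\frac k2\sum_{a+b=k,\ a\neq b}\ \sum_{l\in\ZM}
\frac{(a-b)\,c_{abl}(s)\,c_{b,a,-l}(s)\,s^{|l|}}{(a-b)\rho(s)-l}
\]
equals the coefficient of $I_1^{k-1}$ in $[R']$, which is holomorphic
at $s_0$.

The terms of this sum that are not resonant at $s_0$ add up to a
holomorphic function. In the resonant terms, the denominator is
$(a-b)\varepsilon$. We multiply by $\varepsilon$ and let
$\varepsilon\to0$. Since $R$ is real,
$c_{b,a,-l}(s_0)=\overline{c_{abl}(s_0)}$, and we get
\[
\sum_{a+b=k,\ (a-b)\rho(s_0)=l}|c_{abl}(s_0)|^2\,s_0^{|l|}=0 .
\]
As $s_0>0$, all these coefficients vanish. This contradicts the choice
of $k$.
\end{proof}

\subsection{Convergence}

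The iteration below is of Bruno--R\"ussmann
type~\cite{bruno,russmann}. As in Ito's theorem~\cite{ito}, the
divisors are allowed to vanish, because the divisions are exact.

\begin{prop}\label{prop:conv}
If \textup{(L)} holds on $S$, then $K_s$ is equivalent to $N_s$ for
every $s\in S$. The conjugating maps $\Phi_s$ are uniformly bounded on
a fixed polydisc, and they are real for real $s$.
\end{prop}

\begin{proof}
With the convention $\partial\{0\}=\{0\}$, put
\[
\Omega(m)=\inf\big\{|k\rho(s)-l|:\ s\in\partial S,\
(k,l)\in\ZM^2\setminus\{0\},\ |k|\leq m\big\}\leq1 .
\]
On the vertical line through $\alpha$ we have
$|k\rho-l|\geq|k\alpha-l|$. On the circle $|\rho-\alpha|=\varrho$ we
have $|k\rho-l|\geq\min_\pm|k(\alpha\pm\varrho)-l|$. The three numbers
$\alpha$, $\alpha\pm\varrho$ satisfy the Bruno condition, and its
dyadic form~\cite{bruno} gives
\begin{equation}\label{equ:brunosum}
\sum_n2^{-n}\log\frac1{\Omega(2^n)}<\infty .
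\end{equation}

We use the standard estimate for Lie series, a consequence of Cauchy's
inequalities. There is $c_0\in(0,1]$ such that, if
$\norm{\chi}_{\kappa,r'}\leq c_0\kappa^2\delta^2$ and $0\leq t\leq1$,
the flow $\Phi^t$ maps the polydisc of radii $(1-\delta)(\kappa,r')$
into that of radii $(\kappa,r')$, and
\[
\|f\circ\Phi^t\|_{(1-\delta)\kappa,(1-\delta)r'}
\leq2\norm{f}_{\kappa,r'}.
\]
Define
\begin{gather*}
m_n=2^n+2,\quad\delta_n=2^{-n-2},\quad
\tau_n=c_0\delta_n^2\,\Omega(2^{n+2}),\quad
\vartheta_n=(\tau_{n+1}/11)^{2^{-n-1}},\\
r_0=2r,\quad r_{n+1}=(1-\delta_n)r_n,\quad
\kappa_{n+1}=\vartheta_n(1-\delta_n)\kappa_n .
\end{gather*}
Then $\inf r_n>r$, and $\inf\kappa_n>0$ by~\eqref{equ:brunosum}. We
construct real Hamiltonians $N_s+R_n$, equivalent to $K_s$, such that
\[
R_n\in\OO_{m_n},\qquad\norm{R_n}_{\kappa_n,r_n}\leq\tau_n\kappa_n^2 .
\]
For $n=0$ this holds if $\kappa_0$ is small, because $R\in\OO_3$.

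Given $R_n$, let $T$ be the part of $R_n^\flat$ of degree less than
$2m_n-2=m_{n+1}$. By Lemma~\ref{lemm:residue}, $[T]=0$, and every other
coefficient of $T$ vanishes at the zeros of its divisor. So
$\{\chi,N_s\}=T$ has a real solution that is holomorphic in $s\in S$.
The maximum principle, applied to each coefficient, gives
\[
\norm{\chi}_{\kappa_n,r_n}\leq
\frac{\tau_n\kappa_n^2}{\Omega(2^{n+2})}=c_0\kappa_n^2\delta_n^2 .
\]
Also $\norm{Q_n}\leq2\tau_n\leq\frac18$ by~\eqref{equ:division}.
Formula~\eqref{equ:step} now defines $R_{n+1}\in\OO_{m_{n+1}}$, of norm
at most $6\tau_n\kappa_n^2$ for the radii $(1-\delta_n)(\kappa_n,r_n)$.
Shrinking the first radius by the factor $\vartheta_n$, we obtain
\[
\kappa_{n+1}^{-2}\norm{R_{n+1}}_{\kappa_{n+1},r_{n+1}}
\leq6(1-\delta_n)^{-2}\vartheta_n^{\,m_{n+1}-2}\tau_n\leq\tau_{n+1}.
\]
This completes the induction.

On the limiting polydisc, the composed symplectic maps take their
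values in the initial polydisc. The products of the factors $1+Q_n$ are
bounded, because $\sum\tau_n<\infty$. The terms of any given degree in
these two sequences are eventually constant. By Montel's theorem both
sequences converge, and the limits form the required equivalence.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:bruno}}

Let $j\in\{0,1,\dots,\infty\}$ be the supremum of the integers $k$ such
that $K_s$ is equivalent to a Hamiltonian $N_s+s^kR$ with $R\in\OO_3$.
Here the equivalence is required to be a real analytic germ at
$(z,s)=(0,0)$.

\medskip\noindent\emph{The case $j=0$.}
An equivalence between $K_0$ and $N_0$, applied to the family $K_s$,
would give $j\geq1$. By Proposition~\ref{prop:conv} with $S=\{0\}$, the
germ $f_0$ is therefore not formally linearizable. So the
steps~\eqref{equ:step}, performed at $s=0$, cannot reduce $K_0$ to
$N_0+\OO_m$ for every $m$. After finitely many of them we reach
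$N_0+\beta I_1^n+\OO_{2n+1}$, with $\beta\neq0$ and $n\geq2$. We apply
the same equivalence to $K_s$ and conclude by Lemma~\ref{lemm:twist}.

\medskip\noindent\emph{The case $1\leq j<\infty$.}
Start from $N_s+s^jR$, and divide $R_0=R|_{s=0}$ by $N_0$, so that
$R_0=N_0Q+R_0^\flat$. A Bruno number satisfies
\begin{equation}\label{equ:expdiv}
|k\alpha-l|\geq e^{-A|k|}\qquad
\text{for all }(k,l)\in\ZM^2\setminus\{0\},
\end{equation}
for some $A$. Hence $\{\chi,N_0\}=R_0^\flat-[R_0]$ has a solution that
is analytic near the origin. Dividing by $1+s^jQ$ and composing with
the time-one map of $s^j\chi$, we get
\[
N_s+s^j[R_0]+s^{j+1}\OO_3 .
\]
Since $j$ is maximal, $[R_0]\neq0$. Thus
$[R_0]=\beta I_1^n+\cdots$ with $\beta\neq0$ and $n\geq2$, and
Lemma~\ref{lemm:twist} applies.

\medskip\noindent\emph{The case $j=\infty$.}
For every $k$, the family $f_s$ is conjugate to its linear part modulo
$s^k$. The Poincar\'e--Dulac procedure and the linearization criterion
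remain valid over the ring $\CM[s]/(s^k)$, since the elements
$\lambda^m-1$, $m\neq0$, are invertible in it. So the coefficients
$b_n$ and $b_n'$ of~\eqref{equ:PD} vanish to infinite order at $s=0$.
Being meromorphic, they vanish on the whole disc $|s|<r^2/4$. Hence (L)
holds on $\{0\}$ and on $S_+$.

By Proposition~\ref{prop:conv}, for all small $s\geq0$ the orbits in
$\{K_s=0\}$ near the origin are the images under $\Phi_s$ of orbits of
$N_s$. Along the latter, $|z|$ is constant. We have $\Phi_s(0)=0$ and
$D\Phi_s(0)=\mathrm{Id}$, and the $\Phi_s$ are uniformly bounded. So
they are invertible on a fixed ball, with uniform Lipschitz bounds.
This confines the orbits with $H\leq0$, and the proof is complete. \qed

\section{The exact threshold for the polynomial example}
\label{sec:threshold}

Some irrational numbers are neither Bruno nor Cremer. For the family
$H_\alpha$, an explicit second order computation covers these as well.

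Let $\alpha$ be irrational and not Cremer. For $q_n\leq|k|<q_{n+1}$ we
have $|k\alpha-l|\geq1/(2q_{n+1})$, so~\eqref{equ:expdiv} still holds.
Put $N=\alpha I_1-I_2$. The equation $\{\chi,N\}=f$ is then solvable
near the origin for every analytic germ $f$ of zero mean in
$(\theta_1,\theta_2)$.

The orbits of $H_\alpha$ of energy $E$ are those of $N-EU$ on its zero
level. By~\eqref{equ:poisson}, $U$ has mean $1$. Two averaging steps,
analytic in $(z,E)$, therefore transform $N-EU$ into
\[
N-E+E^2Z(I)+O(E^3),\qquad
Z=-\frac12\sum_{k\in\ZM^2\setminus\{0\}}
\frac{k\cdot\partial_I|U_k|^2}{k\cdot\omega},
\]
where the $U_k(I)$ are the Fourier coefficients of $U$. Only the
indices $k=(2m,2n)$ occur, and
$|U_k|^2=|w_1|^{2|m|}|w_2|^{2|n|}$. Since
$\sum_{m\geq1}|w|^{2m}=I^2$, the terms with $mn=0$ contribute exactly
$-2I_1/\alpha+2I_2$. Among the others, those with $|m|=|n|=1$ have the
lowest order. We find
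\[
Z=-\frac{2I_1}{\alpha}+2I_2
-\frac{4I_1I_2(I_1+\alpha I_2)}{\alpha^2-1}+O(|I|^5).
\]
Write $Z(I)=Z(I_1,\alpha I_1)+N\tilde Z(I)$, and divide the Hamiltonian
by $1+E^2\tilde Z$. The result is
\[
\Big(\alpha+2E^2\big(\alpha-\tfrac1\alpha\big)\Big)I_1-I_2-E
+E^2\Big(-\frac{4\alpha(\alpha^2+1)}{\alpha^2-1}\,I_1^3
+O(I_1^5)+O(E)\Big).
\]
The coefficient of $I_1^3$ is not zero, so Lemma~\ref{lemm:twist}
applies with $s=E$, $j=2$ and $n=3$. Together with
Theorem~\ref{theo:two}, this gives the following.

\begin{theo}\label{theo:sharp}
Let $\alpha>0$. The origin is stable for
\[
H_\alpha=(\alpha I_1-I_2)\big((1+x_1y_1)^2+x_1^4\big)
\big((1+x_2y_2)^2+x_2^4\big)
\]
if and only if $\alpha$ is irrational and
$\sup_nq_n^{-1}\log q_{n+1}<\infty$. In all other cases it is strongly
unstable.
\end{theo}

\begin{rema}
Along this line of polynomials, the stable parameters have full measure
and the unstable ones form a residual set. When $\alpha$ is irrational
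and neither Bruno nor Cremer, we do not know whether some other
analytic Hamiltonian with two degrees of freedom and the same quadratic
part is unstable.
\end{rema}

\end{document}
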